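\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true,urlcolor=blue,citecolor=blue]{hyperref}

\let\Re\undefined \let\Im\undefined
\DeclareMathOperator{\Re}{Re}
\DeclareMathOperator{\Im}{Im}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Disc}{Disc}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\tr}{tr}
\newcommand{\Z}{\mathbb{Z}} \newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}} \newcommand{\A}{\mathbb{A}}
\newcommand{\E}{\mathbb{E}} \newcommand{\PP}{\mathbb{P}}
\newcommand{\cP}{\mathcal{P}} \newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}} \newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}} \newcommand{\cB}{\mathcal{B}}
\newcommand{\fg}{\mathfrak{g}} \newcommand{\fo}{\mathfrak{o}}
\newcommand{\fa}{\mathfrak{a}} \newcommand{\fb}{\mathfrak{b}}
\newcommand{\fe}{\mathfrak{e}} \newcommand{\fii}{\mathfrak{i}}
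\newcommand{\fn}{\mathfrak{n}} \newcommand{\fm}{\mathfrak{m}}
\newcommand{\fs}{\mathfrak{s}} \newcommand{\fz}{\mathfrak{z}}

\theoremstyle{plain}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{conj}[lemma]{Conjecture}
\newtheorem{claim}[lemma]{Claim}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\begin{document}

\title[Moments and Large Values of Dedekind Zeta Functions]{Moments and Large Central Values of Dedekind Zeta Functions of Arbitrary Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix $n\geq 3$, and let $K$ run over the $S_n$-fields defined by monic integer polynomials of height at most $H$. For every real $k\geq 2$ we prove that the $k$-th absolute moment of $\zeta_K(1/2)$ is $\gg(\log H)^{k(k+1)/2}$, the order predicted by Keating and Snaith. We also show that at least $X^{1/4-\epsilon}$ $S_n$-fields of discriminant at most $X$ satisfy $\zeta_K(1/2)<-\exp(c\sqrt{\log X/\log\log X})$. Both results are unconditional. The main new estimate is a mean square bound for the factor by which the zeta function of $\Z[x]/(f)$ differs from that of its field of fractions.
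\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Central Values: from Quadratic Fields to $S_n$-Fields}
A number field $K$ of degree $n$ is an \emph{$S_n$-field} if its normal closure has Galois group $S_n$. In that case
\[
\zeta_K(s)=\zeta(s)L(s,\rho_K),
\]
where $\rho_K$ is an irreducible Artin representation of dimension $n-1$. Since $\zeta(1/2)<0$, the real number $L(1/2,\rho_K)$ is defined without any appeal to Artin's conjecture. A conjecture of Serre, together with the generalized Riemann hypothesis, predicts that it is always positive; see the introduction of \cite{SST21}.

For arbitrary $n$, the basic family of such fields comes from polynomials. Give $f=x^n+a_1x^{n-1}+\cdots+a_n$ the height $\hgt(f)=\max_i|a_i|^{1/i}$. If $f\in\Z[x]$ has Galois group $S_n$, put $K_f=\Q[x]/(f)$ and $L_f=L(1/2,\rho_{K_f})$. The expected symmetry type of this family is symplectic (see \cite{SaShT} and \cite{SST15}). The conjectures of Keating and Snaith \cite{KS00} and of Conrey and Farmer \cite{CF00} therefore predict the following order of magnitude.

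\begin{conj}\label{conj}
Let $k>0$. The mean of $|L_f|^k$ over the polynomials $f$ of height at most $H$ with Galois group $S_n$ is $\asymp(\log H)^{k(k+1)/2}$.
\end{conj}

Much is known for quadratic fields. Jutila \cite{Jut81} proved that infinitely many central values are nonzero, and Soundararajan \cite{Sou00} obtained a positive proportion. Lower bounds of the conjectured order for moments go back to Rudnick and Soundararajan \cite{RuS06}. The resonance method \cite{Sou08} gives central values as large as $\exp(c\sqrt{\log|D_K|/\log\log|D_K|})$, where $D_K$ is the discriminant.

For $n=3$, Shankar, S\"odergren and Templier \cite{SST21} proved that $L(1/2,\rho_K)>0$ for infinitely many $K$, in a quantitative form. Their first moment formula has a remainder, coming from non-maximal orders, which itself involves central values. For $n\geq5$ we know of no published proof that infinitely many $L(1/2,\rho_K)$ are nonzero. The recent results on moments and extreme values that hold in every degree concern other aspects: a fixed field on the critical line \cite{GKT26}, \cite{Hag26}, or the point $s=1$ \cite{ZZ26}.

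\subsection{Statement of the Main Results}
Fix $n\geq3$, and put
\[
N=\frac{n(n+1)}2,\qquad M=\frac{n(n-1)}2,\qquad \theta=\frac1{n^2}.
\]
A \emph{local specification} $\Sigma$ prescribes the \'etale algebra $K\otimes\Q_v$ at finitely many places $v$, including $v=\infty$. Let $\cF_\Sigma(H)$ be the set of monic $f\in\Z[x]$ of degree $n$ and height at most $H$ such that $K_f$ is an $S_n$-field satisfying $\Sigma$. It has $\asymp H^N$ elements. Our first result is the lower bound in Conjecture \ref{conj} for $k\geq2$.

\begin{thmx}\label{A}
Let $n\geq3$, let $\Sigma$ be a local specification, and let $k\geq2$ be real. For all sufficiently large $H$,
\[
\sum_{\substack{f\in\cF_\Sigma(H)\\ L_f>0}}L_f^{\,k}\ \gg_{n,k,\Sigma}\ H^N(\log H)^{k(k+1)/2}.
\]
\end{thmx}

\begin{remark}
\begin{enumerate}
\item[(1).] The theorem concerns the $L$-functions of the fields $K_f$. The zeta function of the order $\Z[x]/(f)$ is easier to average. At $s=1/2$, however, it can exceed $\zeta_{K_f}$ by a power of $H$, so a lower bound for its moments does not imply one for $L_f$.
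\item[(2).] We control that discrepancy in mean square, and this is the source of the restriction $k\geq2$. We do not prove the upper bound in Conjecture \ref{conj}.
\end{enumerate}
\end{remark}

\subsubsection{Basic Notation}\label{notation}
For a ring $A$, let $\cP(A)\simeq A^n$ be the set of monic polynomials of degree $n$ over $A$. A unit $u$ acts on it by \emph{scaling}, $f(x)\mapsto u^nf(x/u)$. Over $\R$ we write $f_H(x)=H^{-n}f(Hx)$.

We work in a subfamily of $\cF_\Sigma(H)$. Let $p_0$ be a large constant depending only on $n$. Fix an integer $Q_0$ divisible by all primes $p\leq p_0$, and a nonempty set $\Omega\subset\cP(\Z/Q_0\Z)$ stable under scaling, such that every $f\in\cP(\Z)$ with reduction in $\Omega$ has these properties:
\begin{enumerate}
\item[(i)] $f$ is irreducible modulo a fixed prime $p_1\mid Q_0$;
\item[(ii)] $f$ has Galois group $S_n$, and $K_f$ satisfies $\Sigma$ at the finite places;
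\item[(iii)] $v_p(\Disc f)\ll1$ for all $p\mid Q_0$.
\end{enumerate}
Krasner's lemma makes this possible. The Galois group is forced by prescribing the factorization types $(n)$, $(n-1,1)$ and $(2,1,\dots,1)$ at three extra primes.

Fix also a prime $\ell\nmid Q_0$, and a closed box $\cB\subset\cP(\R)$ with nonempty interior whose elements have height at most $1$, nonzero discriminant, and the signature given by $\Sigma$. Put
\[
\cF(H)=\{f\in\cP(\Z):\ f\bmod Q_0\in\Omega,\ f_H\in\cB\}\subset\cF_\Sigma(H).
\]
For $f\in\cF(H)$, the roots of $f$ are $O(H)$ and $|\Disc f|\asymp H^{2M}$. Let $\ind(f)$ be the index of $R_f=\Z[x]/(f)$ in the maximal order, and let
\[
\zeta_f(s)=\sum_{0\neq I\subset R_f}[R_f:I]^{-s}=\prod_p\zeta_{f,p}(s)
\]
be the sum over all nonzero ideals.

The symbols $\PP$ and $\E$ denote probability and expectation for the Haar measure on $\cP(\widehat\Z)$, and $\tau$ is the divisor function. Exponents denoted by $C,C',C_0,C_1$ depend only on $n$. Implied constants may also depend on the choices above and on $k$ and $\epsilon$.

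\subsubsection{Large Values}
The same estimates give an analogue, in every degree, of the large values found in \cite{Sou08}.

\begin{thmx}\label{B}
Let $n\geq3$ and $\epsilon>0$. There is $c=c(n,\epsilon)>0$ such that, for every local specification $\Sigma$ and all sufficiently large $X$, at least $X^{1/4-\epsilon}$ non-isomorphic $S_n$-fields $K$ satisfying $\Sigma$ have $|D_K|\leq X$ and
\[
L(1/2,\rho_K)\geq\exp\left(c\sqrt{\frac{\log X}{\log\log X}}\right).
\]
\end{thmx}

In particular, in each degree and signature the numbers $\zeta_K(1/2)$ attached to $S_n$-fields are unbounded below.

\subsection{Method of Proof and Plan of the Paper}
Zagier, and then Jacquet and Zagier \cite{JZ87}, integrated the kernel of the trace formula against an Eisenstein series. On $\GL(n)$ the elliptic terms of such an integral unfold to Dedekind zeta functions of degree $n$, and they can be isolated by a test function that is elliptic at one place; see Flicker \cite{Fli92} and Yang \cite{Yan20}. We use these two devices on the Lie algebra, a setting considered by Cheng \cite{Che20}. The facts we need are proved in Section \ref{sec2}.

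In Section \ref{sec3} we apply Poisson summation, after which only nilpotent matrices matter. We do not evaluate their contribution. Homogeneity at the prime $\ell$ shows that it satisfies a linear recurrence under $H\mapsto\ell H$, and two characteristic roots dominate near $s=1/2$. This gives the first moment of $\zeta_f(1/2)$ with a congruence weight (Theorem \ref{C}).

Section \ref{sec4} passes from orders to fields. We have $\zeta_f(1/2)=J(f)\zeta_{K_f}(1/2)$ with $J(f)>0$, and $J(f)$ is large when the curve $f=0$ on $\operatorname{Spec}\Z[x]$ is very singular. The congruences defining such singularities can have modulus far larger than $H$. We count the polynomials with a given cluster of infinitely near singular points by an arithmetic form of Clifford's theorem. The outcome, Theorem \ref{D}, is a weighted mean square bound for $J(f)$ outside a negligible set.

In Section \ref{sec5} we choose the weights and deduce Theorems \ref{A} and \ref{B}. The use of H\"older's inequality follows \cite{RuS06}, and the resonance argument follows \cite{Sou08}. The products of truncated exponentials are those of Harper \cite{Har13}, Radziwi{\l}{\l} and Soundararajan \cite{RaS15}, and Heap and Soundararajan \cite{HS22}.

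\section{Contributions from Elliptic Classes}\label{sec2}

\subsection{Counting Ideals}
The parametrization in the next proof is classical; see \cite{Sze52}, and compare the count of ideals in \cite{Yun13}.

\begin{lemma}\label{ideals}
Let $\fo$ be the ring of integers of a finite unramified extension of $\Q_p$, with residue field of order $q$. For a monic $f\in\fo[x]$ of degree at most $n$, let $a_j$ be the number of ideals of index $q^j$ in $\fo[x]/(f)$.
\begin{enumerate}
\item[(a)] We have $a_j\leq(j+1)^nq^j$, and $a_j\ll_n(j+1)^nq^{\,j-\max(1,\theta j)}$ for $j\geq1$.
\item[(b)] For $\Re(s)>0$ we have $\E[\zeta_{f,p}(s)]=A_p(s):=\prod_{i=1}^n(1-p^{-is})^{-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $I\subset\fo[x]$ be an ideal of index $q^j$. The coefficients of $x^i$ in the elements of $I$ of degree at most $i$ form an ideal $p^{c_i}\fo$. Then $c_0\geq c_1\geq\cdots$ and $\sum c_i=j$. Put $e_i=c_{i-1}-c_i$, so that $j=\sum ie_i$.

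Choose an $\fo$-basis $g_0,g_1,\dots$ of $I$ such that $g_i$ has leading term $p^{c_i}x^i$. Then
\[
p^{e_i}g_i=xg_{i-1}+\sum_{m<i}r_{im}g_m,\qquad r_{im}\in\fo .
\]
There is exactly one such basis for which every $r_{im}$ lies in a fixed set of representatives modulo $p^{e_i}$. By induction $g_i=p^{c_i}h_i$, where $h_0=1$ and
\begin{equation}\label{hi}
h_i=xh_{i-1}+\sum_{m<i}r_{im}p^{c_m-c_{i-1}}h_m\in\fo[x].
\end{equation}
Conversely, any choice of the $r_{im}$ defines an ideal. So there are $\prod q^{ie_i}=q^j$ ideals with a given sequence $(c_i)$.

The ideal $I$ contains a monic polynomial of degree $n$ if and only if $c_n=0$. In that case it contains a proportion $q^{-j}$ of them. This proves (b) and the first bound in (a).

Now suppose that $f\in I$ and $e_i>0$. By \eqref{hi}, $I\subset(h_i,p^{e_i})$. Hence every root $\beta$ of $h_i$ satisfies $|f(\beta)|_p\leq p^{-e_i}$, and so lies within $p^{-e_i/n}$ of a root of $f$. The sum of the roots of $h_i$ therefore lies in one of at most $n^n$ classes modulo $p^{\lceil e_i/n\rceil}$. Once $h_{i-1}$ is given, \eqref{hi} shows that the same holds for $r_{i,i-1}$. Since $\sum_i\lceil e_i/n\rceil\geq\max(1,\theta j)$, the second bound follows.
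\end{proof}

For a function $w$ on $\cP(\Z/Q\Z)$ and $\Re(s)>0$, define
\[
\E_s[w]=\E\bigg[w(f)\prod_{p\mid Q}\frac{\zeta_{f,p}(s)}{A_p(s)}\bigg],\qquad A(s)=\zeta(s)\zeta(2s)\cdots\zeta(ns).
\]
The function $\E_s[w]$ is holomorphic, and it does not change if $Q$ is replaced by a multiple. It is $O(Q\|w\|_\infty)$ for $\Re(s)\geq1/4$. For $\Re(s)>1$ we have $\E[w\zeta_f(s)]=A(s)\E_s[w]$.

\subsection{Unfolding the Eisenstein Series}
Let $G=\GL(n)$, and let $\fg$ be the space of $n\times n$ matrices. Vectors are rows, and $f_X$ is the characteristic polynomial of $X$. For Schwartz--Bruhat functions $\varphi$ on $\fg(\A)$ and $\Phi$ on $\A^n$, where $\A$ is the adele ring of $\Q$, put
\begin{align*}
\Theta^\varphi(g)&=\sum_{X\in\fg(\Q)}\varphi(g^{-1}Xg),\\
E(g,\Phi,s)&=|\det g|^s\int_{\Q^\times\backslash\A^\times}\sum_{0\neq v\in\Q^n}\Phi(tvg)|t|^{ns}d^\times t .
\end{align*}
By \cite[\S4]{JS81}, $E(g,\Phi,s)$ converges absolutely for $\Re(s)>1$ and continues holomorphically to $s\neq0,1$. It has moderate growth in $g$, locally uniformly in $s$, and it satisfies $E(g,\Phi,s)=E({}^tg^{-1},\widehat\Phi,1-s)$. Define
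\[
I(s,\varphi,\Phi)=\int_{\A^\times G(\Q)\backslash G(\A)}\Theta^\varphi(g)E(g,\Phi,s)\,dg.
\]
We call $\varphi$ \emph{elliptic} if it is supported on matrices whose component at $p_1$ is integral and has irreducible characteristic polynomial modulo $p_1$.

A function $w$ on $\cP(\Z/Q\Z)$ is \emph{admissible} if $Q_0\mid Q$, $\ell\nmid Q$, and $w$ is invariant under scaling and supported over $\Omega$. Given such a $w$, a Schwartz function $\psi$ on $\fg(\R)$, and $H\geq1$, we write $I(s;\psi,H)$ for the integral attached to
\begin{equation}\label{test}
\begin{aligned}
\varphi(X)&=\psi(X_\infty/H)\,\mathbf 1_{\fg(\widehat\Z)}(X_{\mathrm{fin}})\,w(f_{X_{\mathrm{fin}}}),\\
\Phi(v)&=e^{-\pi|v_\infty|^2}\mathbf 1_{\widehat\Z^n}(v_{\mathrm{fin}}).
\end{aligned}
\end{equation}

\begin{lemma}\label{conv}
If $\varphi$ is elliptic, then $I(s,\varphi,\Phi)$ converges absolutely and is holomorphic for $s\neq0,1$. There are $C_0\geq1$ and a Schwartz norm $\|\cdot\|_{\mathcal S}$ such that
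\[
I(s;\psi,H)\ll\|w\|_\infty\|\psi\|_{\mathcal S}H^{C_0}\qquad\text{for }|s-1/2|\leq1/4.
\]
\end{lemma}

\begin{proof}
On a Siegel set, $g=a\omega$, where $\omega$ lies in a compact set and $a=\operatorname{diag}(a_1,\dots,a_n)$ is a real matrix with $a_i/a_{i+1}\gg1$. Put $y=a_1/a_n$.

The matrices $X$ that contribute to $\Theta^\varphi(g)$ lie in a fixed lattice and have irreducible characteristic polynomial. So for every $r<n$ there is a nonzero entry $X_{ij}$ with $j\leq r<i$. It follows that $\|a^{-1}Xa\|\gg y^{1/n}$. Also $\|a^{-1}Xa\|\gg\|X\|/y$. Hence
\[
\|a^{-1}Xa\|^{2n+1}\gg y\|X\|.
\]
Thus $\Theta^\varphi$ is rapidly decreasing. For \eqref{test} and large $b$ it is $O(\|w\|_\infty H^{(2n+1)b}y^{-b})$ times a Schwartz norm of $\psi$. The moderate growth of $E$ completes the proof.
\end{proof}

Let $v_0=(1,0,\dots,0)$. Let $C_f$ be the companion matrix of $f$ for which $v_0,v_0C_f,\dots,v_0C_f^{n-1}$ is the standard basis, and put
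\[
Z(f,s;\psi)=\int_{G(\R)}\psi(g^{-1}C_fg)\,e^{-\pi|v_0g|^2}|\det g|^s\,dg.
\]

\begin{lemma}\label{unfold}
For admissible $w$ and $\Re(s)>1$,
\[
I(s;\psi,H)=H^{Ms}\sum_{f\in\cP(\Z)}w(f)\zeta_f(s)Z(f_H,s;\psi).
\]
\end{lemma}

\begin{proof}
If $f$ is irreducible, $G(\Q)$ acts simply transitively on the pairs $(X,v)$ with $f_X=f$ and $v\neq0$. Therefore
\[
I(s;\psi,H)=\sum_f\int_{G(\A)}\varphi(g^{-1}C_fg)\Phi(v_0g)|\det g|^s\,dg,
\]
where each $G(\Z_p)$ has volume $1$.

At $p$, identify $\Q_p^n$ with $R_f\otimes\Q_p$, and put $R=R_f\otimes\Z_p$. The local integral is the sum of $[\Lambda:R]^{-s}$ over the $R$-stable lattices $\Lambda=\Z_p^ng^{-1}$ containing $R$. Since $R$ is Gorenstein, duality matches these lattices with the ideals of the same index. The local integral is therefore $\zeta_{f,p}(s)$, as in \cite{Yun13}.

At the real place, $C_f/H=h^{-1}C_{f_H}h$ with $h=\operatorname{diag}(1,H^{-1},\dots,H^{1-n})$, and $v_0h=v_0$. Replacing $g$ by $h^{-1}g$ gives $H^{Ms}Z(f_H,s;\psi)$.
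\end{proof}

\subsection{The Archimedean Integral}
Let $\Delta(X,v)$ be the determinant with rows $v,vX,\dots,vX^{n-1}$. The map $(f,g)\mapsto(g^{-1}C_fg,v_0g)$ is an isomorphism of varieties from $\cP\times G$ onto $\{\Delta\neq0\}$, and $\Delta=\det g$. Its Jacobian at $g=1$ is a polynomial in $f$ without complex zeros, and hence a constant. By equivariance we may normalize $dg$ so that
\begin{equation}\label{jac}
dX\,dv=|\det g|\,dg\,df .
\end{equation}

Fix a nonzero $\phi\in C_c^\infty(\fg(\R))$ that is nonnegative, invariant under transposition, and supported on $\{X:f_X\in\cB\}$.

\begin{lemma}\label{arch}
Let $\psi$ be a Schwartz function on $\fg(\R)$.
\begin{enumerate}
\item[(a)] The integral
\[
B(s;\psi)=\iint\psi(X)e^{-\pi|v|^2}|\Delta(X,v)|^{s-1}dX\,dv
\]
converges absolutely for $\Re(s)>0$. It is bounded, locally uniformly in $s$, by a Schwartz norm of $\psi$.
\item[(b)] For real $s>n$, the function $f\mapsto Z(f,s;\psi)$ is continuous and rapidly decreasing, with integral $B(s;\psi)$.
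\item[(c)] The function $Z(f,s;\phi)$ is holomorphic for $\Re(s)>0$ and vanishes unless $f\in\cB$. Moreover $0\leq Z(f,1/2;\phi)\ll1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $X$ and $v$ have independent standard Gaussian entries. Rotate $v$ to $|v|v_0$. Then $|\Delta(X,v)|=|v|^n|\Delta(X',v')|$, where $X'$ is the lower right block of size $n-1$ of the rotated matrix and $v'$ consists of the last $n-1$ entries of its first row. By induction, the mean of $|\Delta|^{\sigma-1}$ is the product over $j\leq n$ of the Gaussian means of $|v|^{j(\sigma-1)}$ on $\R^j$. These are finite for $\sigma>0$. Since $\Delta$ is homogeneous, $|\Delta|^{\sigma-1}dX\,dv$ is a tempered measure.

(b) The coefficients of $f$ and the entries of $g$ are polynomials in $X=g^{-1}C_fg$ and $v=v_0g$. So $\psi(X)e^{-\pi|v|^2}$ is $O_b((1+\|f\|+\|g\|)^{-b})$ for every $b$. The measure $|\det g|^sdg$ is a multiple of $|\det g|^{s-n}$ times Lebesgue measure. Now use dominated convergence and \eqref{jac}.

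(c) On the support of $\phi$, the map $X\mapsto f_X$ is a submersion. By \eqref{jac}, $Z(f,s;\phi)$ is the fibre integral of $\phi(X)\int e^{-\pi|v|^2}|\Delta(X,v)|^{s-1}dv$. Here $\Delta(X,\cdot)$ is the norm form of $\R[x]/(f_X)$, up to a scalar and a linear change of variables that are locally continuous in $X$. So the inner integral converges for $\Re(s)>0$, uniformly for $X$ in the support of $\phi$.
\end{proof}

\section{Contributions from the Nilpotent Cone}\label{sec3}

\subsection{Homogeneity at the Prime $\ell$}
Let $\cN\subset\fg(\Q_\ell)$ be the set of nilpotent matrices, and put $V=\Q_\ell^n$. For $F\in C_c^\infty(\cN\times V)$ and $h\in G(\Q_\ell)$, set
\[
F^h(Y,v)=F(h^{-1}Yh,vh),\qquad (TF)(Y,v)=\ell^{n^2}F(Y/\ell,v).
\]
The normal form used below is that of the enhanced nilpotent cone \cite{AH08}, \cite{Tra09}. The orbits that survive are indexed by Frobenius coordinates of partitions, as are the fixed points in Wilson's Calogero--Moser spaces \cite{Wil98}.

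\begin{lemma}\label{homog}
There is a finite list $\mathcal L$ of pairs $(a,b)$ of nonnegative integers, depending only on $n$, with the following properties.
\begin{enumerate}
\item[(a)] The pairs $(M,0)$ and $(0,M)$ each occur once. All other pairs satisfy $a+b\leq M-1$.
\item[(b)] Suppose $\Im(s)\log\ell\notin\pi\Q$. Let $D$ be a distribution on $\cN\times V$ with $D(F^h)=|\det h|_\ell^{-s}D(F)$ for all $F$ and $h$. Then
\[
D\circ\prod_{(a,b)\in\mathcal L}\big(T-\ell^{N+as+b(1-s)}\big)=0 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Given $(Y,v)$, regard $V$ as a $\Q_\ell[t]$-module with $t$ acting by $Y$. We can write
\[
V=\bigoplus_{i=1}^r\Q_\ell[t]u_i,\qquad \Q_\ell[t]u_i\simeq\Q_\ell[t]/(t^{l_i}),\qquad v=\sum_it^{\nu_i}u_i,\quad 0\leq\nu_i\leq l_i .
\]
In particular there are finitely many orbits. Put $\mu_i=l_i-\nu_i$. Give $t^cu_i$ the degree $c-\nu_i$, and let $h$ act by $\ell^j$ in degree $j$. Then $vh=v$ and $h^{-1}Yh=\ell Y$. So every orbit is stable under $(Y,v)\mapsto(\ell Y,v)$.

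Filter $\cN\times V$ by closed unions of orbits. By the theory of distributions on totally disconnected spaces \cite[\S1]{BZ76}, it suffices to find the action of $T$ on the equivariant distributions of each single orbit $S\backslash G(\Q_\ell)$. These form a space of dimension at most one. It is zero unless $|\det|_\ell^s$ agrees on the stabilizer $S$ with a power of the modulus character, which is positive. By the hypothesis on $s$, this forces $|\det|_\ell=1$ on $S$. Then $S$ is unimodular, and the distribution is a multiple of
\begin{equation}\label{orb}
\int_{S\backslash G(\Q_\ell)}F(g^{-1}Yg,vg)|\det g|_\ell^s\,dg .
\end{equation}

If some $\mu_j$ is zero, $S$ contains the scalars on the $j$-th summand, and the orbit is excluded. If $\nu_i\leq\nu_j$ and $\mu_i\geq\mu_j$ for some $i\neq j$, replacing $u_i$ by $u_i+t^{\nu_j-\nu_i}u_j$ leads back to that case. After reordering, we may thus assume
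\[
\mu_1>\cdots>\mu_r\geq1,\qquad \nu_1>\cdots>\nu_r\geq0.
\]

For a graded space, let $d(\cdot)$ be the sum of the degrees in a homogeneous basis. Let $\fs$ be the Lie algebra of $S$. The substitution $g\mapsto hg$ shows that $T$ multiplies \eqref{orb} by
\[
\ell^{\,n^2-s\,d(V)-d(\fs)},\qquad\text{where}\quad d(V)=\sum_i\binom{\mu_i}2-\sum_i\binom{\nu_i+1}2 .
\]
The centralizer $\fz$ of $Y$ has as a basis the maps $u_i\mapsto t^cu_j$ with $\max(0,l_j-l_i)\leq c<l_j$. Such a map has degree $c+\nu_i-\nu_j\geq0$. Put $\gamma=\sum_{i<j}l_j$. Summing the degrees gives
\[
d(\fz)=\sum_i\binom{l_i}2+\sum_{i<j}l_j(l_i-1)=M-\gamma .
\]
The space $\fs$ is the kernel of evaluation at $v$ on $\fz$. The image is the part of $V$ of nonnegative degree. Hence $d(\fs)=M-\gamma-\sum\binom{\mu_i}2$. The eigenvalue of $T$ is therefore $\ell^{N+as+b(1-s)}$, with
\[
a=\gamma+\sum_i\binom{\nu_i+1}2,\qquad b=\gamma+\sum_i\binom{\mu_i}2 .
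\]

Let $\mathcal L$ be the list of these pairs. Then (b) holds. Moreover
\[
M-a-b=\sum_{i<j}(l_i-2)l_j+\sum_i(\mu_i-1)\nu_i ,
\]
and $l_i\geq3$ for $i<r$. The right side is positive unless $r=1$ and $(\mu_1,\nu_1)$ is $(1,n-1)$ or $(n,0)$. These two cases give $(M,0)$ and $(0,M)$, which proves (a).
\end{proof}

\subsection{The Twisted First Moment}
Fourier transforms on $\fg$ are taken with respect to $\tr(XY)$. For admissible $w$, set
\begin{align*}
\cM(s;\psi,H)&=A(s)B(s;\psi)\E_s[w]H^{M(s-1/2)},\\
\cM(\psi,H)&=\lim_{s\to1/2}\big(\cM(s;\psi,H)+\cM(1-s;\psi,H)\big).
\end{align*}
The limit exists, because the simple poles coming from $\zeta(2s)$ cancel. Let $\Gamma$ be the circle $|s-1/2|=1/(10M\log\ell)$. Enlarging $\|\cdot\|_{\mathcal S}$ if necessary, the maximum principle inside $\Gamma$ gives
\begin{equation}\label{mainbound}
\cM(\psi,H)\ll\|w\|_\infty\|\psi\|_{\mathcal S}\,QH .
\end{equation}

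\begin{prop}\label{band}
Let $\psi$ be a Schwartz function invariant under transposition, with $\widehat\psi$ supported on matrices of operator norm at most $R$, where $R\geq1$. Let $H_0>QR$, and let $H=\ell^jH_0$ with $j\geq0$ an integer. Then
\[
H^{-M/2}I(1/2;\psi,H)=H^N\cM(\psi,H)+O\big(\|w\|_\infty\|\psi\|_{\mathcal S}H_0^{C_0}H^{N-1/3}\big).
\]
\end{prop}

\begin{proof}
\emph{Step 1: a recurrence.} Let $U\subset\fg(\Q_\ell)$ be the open and closed set of matrices with integral characteristic polynomial. Take the test functions \eqref{test} with $H_0$ in place of $H$. Replace their components at $\ell$ by an arbitrary $\Phi_\ell$ and a function $\varphi_\ell$ with $\xi=\widehat\varphi_\ell\in C_c^\infty(U)$. The function $\varphi$ is still elliptic.

Poisson summation gives $\Theta^\varphi=\Theta^{\widehat\varphi}$. Suppose that $\widehat\varphi(g^{-1}Yg)\neq0$ with $Y\in\fg(\Q)$. Then $QY$ has integral characteristic polynomial, and its eigenvalues have absolute value at most $QR/H_0<1$. So $Y$ is nilpotent.

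It follows that $I(s,\varphi,\Phi)$ depends only on the restriction of $\xi\otimes\Phi_\ell$ to $\cN\times V$. It defines a distribution $D$ on that space. Right translation of $g$ by $h$ shows that $D(F^h)=|\det h|_\ell^{-s}D(F)$.

Let $F$ be the characteristic function of the integral points of $\cN\times V$. Then $T^jF$ corresponds to $\varphi_\ell=\mathbf 1_{\ell^{-j}\fg(\Z_\ell)}$. Replacing $X$ by $\ell^{-j}X$ in $\Theta^\varphi$, and using the invariance of $w$ under scaling, we find
\[
D(T^jF)=I(s;\psi,\ell^jH_0)=:u_j(s).
\]
Lemma \ref{homog} now gives
\begin{equation}\label{gen}
\sum_{j\geq0}u_j(s)z^j=P(s,z)\prod_{(a,b)\in\mathcal L}\big(1-\ell^{N+as+b(1-s)}z\big)^{-1},
\end{equation}
where $P$ is a polynomial in $z$ of degree less than $\#\mathcal L$. This holds for a dense set of $s$, and hence for all $s\neq0,1$. The coefficients of $P$ are linear combinations of the $u_j(s)$ with $j<\#\mathcal L$. By Lemma \ref{conv} they are $O(\|w\|_\infty\|\psi\|_{\mathcal S}H_0^{C_0})$ for $s\in\Gamma$.

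\emph{Step 2: the leading coefficients.} Let $c_+(s)$ and $c_-(s)$ be the coefficients of $(1-\ell^{N+Ms}z)^{-1}$ and $(1-\ell^{N+M(1-s)}z)^{-1}$ in the partial fraction expansion of \eqref{gen}. They are meromorphic in $s$.

Let $s>n$ be real. Then $N+Ms$ is strictly the largest exponent, so $c_+(s)=\lim_j\ell^{-j(N+Ms)}u_j(s)$. Each Dirichlet coefficient of $\zeta_f(s)$ is periodic in $f$, and the series converges uniformly in $f$ by Lemma \ref{ideals}(a). By Lemmas \ref{unfold} and \ref{arch}(b), the limit is a limit of Riemann sums. It equals
\[
c_+(s)=H_0^{N+Ms}A(s)\E_s[w]B(s;\psi).
\]
By continuation this holds for $\Re(s)>0$.

Invariance under transposition gives $\Theta^\varphi({}^tg^{-1})=\Theta^\varphi(g)$ for \eqref{test}, and $\widehat\Phi=\Phi$. So $u_j(s)=u_j(1-s)$, and hence $c_-(s)=c_+(1-s)$.

\emph{Step 3: the remaining terms.} For $s\in\Gamma$, the two leading exponents have real part at least $N+M/2-1/10$, and they give distinct poles in $z$. The other exponents have real part at most $N+M/2-2/5$. Apply Cauchy's formula to \eqref{gen} on the circle $|z|=\ell^{-(N+M/2-1/3)}$. This gives
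\begin{align*}
u_j(s)={}&H^{N+M/2}\big(\cM(s;\psi,H)+\cM(1-s;\psi,H)\big)\\
&+O\big(\|w\|_\infty\|\psi\|_{\mathcal S}H_0^{C_0}H^{N+M/2-1/3}\big).
\end{align*}
The maximum principle extends the estimate to $s=1/2$.
\end{proof}

Put $m(s)=(s-1/2)A(s)B(s;\phi)$. It is holomorphic near $s=1/2$, and
\[
m(1/2)=\tfrac12\,\zeta(1/2)\,\zeta(3/2)\zeta(2)\cdots\zeta(n/2)\,B(1/2;\phi)<0 ,
\]
where the factors after $\zeta(1/2)$ are the $\zeta(i/2)$ with $3\leq i\leq n$.

\begin{thmx}\label{C}
There is $C_1=C_1(n)\geq1$ such that, for every admissible $w$ of modulus $Q$ and every $H\geq1$,
\begin{align*}
\sum_{f\in\cF(H)}w(f)\zeta_f(\tfrac12)Z(f_H,\tfrac12;\phi)={}&2H^N\frac{d}{ds}\Big(m(s)\E_s[w]H^{M(s-1/2)}\Big)\Big|_{s=1/2}\\
&+O\big(\|w\|_\infty Q^{C_1}H^{N-1/4}\big).
\end{align*}
\end{thmx}

\begin{proof}
For $\psi=\phi$ the sum in Lemma \ref{unfold} is finite. Each term continues to $\Re(s)>0$, by Lemma \ref{arch}(c) and the continuation of $\zeta_f$ recalled in Section \ref{local}. So the left side is $H^{-M/2}I(1/2;\phi,H)$. The main term is $H^N\cM(\phi,H)$.

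Put $R=H^{1/(12C_0)}$. If $\ell QR>H$, then $Q\gg H^{1/2}$, and the assertion follows from Lemma \ref{conv} and \eqref{mainbound} when $C_1$ is large. Otherwise choose $H_0\in(QR,\ell QR]$ such that $H/H_0$ is a power of $\ell$.

Let $\chi$ be a smooth function on $\fg(\R)$, invariant under transposition, supported in the unit ball and equal to $1$ near $0$. Define $\psi$ by $\widehat\psi(Y)=\widehat\phi(Y)\chi(Y/R)$. Then $\|\phi-\psi\|_{\mathcal S}\ll_bR^{-b}$ for every $b$. Apply Proposition \ref{band} to $\psi$, and Lemma \ref{conv} and \eqref{mainbound} to $\phi-\psi$.
\end{proof}

We shall apply Theorem \ref{C} to sums of weights with different moduli. For a function $W$ on $\cP(\widehat\Z)$, let
\[
\|W\|=\inf\sum_iQ_i^{C_1}\|w_i\|_\infty .
\]
The infimum is over finite decompositions $W=\sum w_i$, where $w_i$ is a scaling invariant function on $\cP(\Z/Q_i\Z)$ and $\ell\nmid Q_i$. Then $\|W\|_\infty\leq\|W\|$ and $\|W_1W_2\|\leq\|W_1\|\|W_2\|$.

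\section{Contributions from Non-maximal Orders}\label{sec4}

\subsection{Local Theory}\label{local}
Let $f\in\cF(H)$, and regard $\operatorname{Spec}R_f$ as a curve on the regular surface $\mathcal X=\operatorname{Spec}\Z[x]$. For a closed point $y$ of this curve, let $q_y$ be the order of the residue field and $\mu_y$ the multiplicity. Let $R_y$ be the completed local ring, and $q_y^{\delta_y}$ its index in its normalization. Let $a_j$ be the number of ideals of colength $j$ in $R_y$, and put
\[
J_y(s)=\prod_{\mathfrak p\mid y}(1-\mathrm N\mathfrak p^{-s})\sum_{j\geq0}a_jq_y^{-js},
\]
where $\mathfrak p$ runs over the primes of $K_f$ above $y$.

Yun \cite[Theorem 2.5]{Yun13} proved that $J_y(s)$ is a polynomial in $q_y^{-s}$ of degree $2\delta_y$, with constant term $1$, and that
\begin{equation}\label{yun}
J_y(s)=q_y^{\delta_y(1-2s)}J_y(1-s).
\end{equation}
(He counts submodules of the dual of $R_y$, which is isomorphic to $R_y$ here.) Consequently $\zeta_f(s)=\zeta_{K_f}(s)\prod_yJ_y(s)$. It also follows that $\sum a_jq_y^{-js}$ converges for $s>0$, so $J_y(1/2)>0$. Writing $J(f)=\prod_yJ_y(1/2)$, we have
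\begin{equation}\label{factor}
\zeta_f(1/2)=\zeta(1/2)L_fJ(f),\qquad J(f)>0.
\end{equation}

\begin{lemma}\label{Jlocal}
Write $q=q_y$ and $\delta=\delta_y$. Then
\[
J_y(1/2)\ll_n(\delta+1)^{n+1}\times
\begin{cases}
1&\text{if }\mu_y\leq2,\\
\min\big(q^{\delta/2-1},\,q^{\delta(1/2-\theta)}\big)&\text{if }\mu_y\geq3.
\end{cases}
\]
\end{lemma}

\begin{proof}
By \eqref{yun}, $J_y(1/2)\leq2^{n+1}\sum_{j\leq\delta}a_jq^{-j/2}$. By Hensel's lemma, $R_y$ contains the unramified ring $\fo$ with residue field of order $q$. So $R_y\simeq\fo[x]/(f_y)$, with $f_y$ monic of degree at most $n$. If $\mu_y\geq3$, then $\delta\geq3$ (see \eqref{blow} below), and the bound follows from Lemma \ref{ideals}(a). If $\mu_y=1$, then $J_y=1$.

Let $\mu_y=2$. It is enough to prove that $a_j\leq(j+2)q^{j/2}$. Choose regular parameters $t,u$ in the completed local ring of $\mathcal X$ at $y$, with $t=0$ not tangent to the curve. Then $(f,t)=(u^2,t)$. Let $I\ni f$ be an ideal of colength $j\geq1$.

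If $I+(t)=(u^2,t)$, then $I=(f)+t(I:t)$. So $I$ is determined by $(I:t)$, which contains $f$ and has colength $j-2$.

Otherwise $I=(h,t^j)$, where $h=u-\sum_{1\leq i<j}r_it^i$ and the $r_i$ lie in a fixed set of representatives of the residue field. The regular curve $h=0$ has intersection number at least $j$ with $f=0$. By Noether's formula, each common infinitely near point contributes at most $2$. So the two curves share their first $\lceil j/2\rceil$ points, counting $y$. The curve $f=0$ has at most two points in each infinitesimal neighbourhood of $y$. There are thus at most two choices for $(r_1,\dots,r_{\lceil j/2\rceil-1})$, and at most $2q^{\lfloor j/2\rfloor}$ for $I$.

Hence $a_j\leq a_{j-2}+2q^{j/2}$, and the bound follows by induction.
\end{proof}

\subsection{Clusters of Singular Points}
We use standard properties of blowing up on regular surfaces \cite[\S9.2]{Liu02}. Suppose a curve has multiplicity $\mu$ at a closed point $y$, with local ring $(R,\fm)$. Let $R'$ be the semilocal ring of its strict transform after blowing up $y$. Then $\fm R'$ is invertible, and
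\begin{equation}\label{blow}
[R':\fm R']=q_y^{\mu},\qquad [R':R]=q_y^{\mu(\mu-1)/2}.
\end{equation}
Indeed, $\fm^i/\fm^{i+1}$ has length $\min(i+1,\mu)$, and $\fm^i=\fm^iR'$ for large $i$. Iterating the first formula shows that a point $z$ infinitely near to $y$, of multiplicity $\mu_z$, satisfies $q_z^{\mu_z}\leq q_y^{\mu}$.

By a \emph{cluster} we mean a finite set $\cK$ of closed points of $\mathcal X$, called \emph{base points}, and of points infinitely near to them, with integer weights $2\leq\mu_y\leq n$. We require that $\cK$ contain the predecessors of each of its points. We also require that base points have weight at least $3$ and lie over primes not dividing $Q_0$. A polynomial has \emph{type} $\cK$ if its strict transform has multiplicity exactly $\mu_y$ at every $y\in\cK$. It may have other singular points as well. Put
\[
\fii=\prod_{y\in\cK}q_y^{\mu_y(\mu_y-1)/2},\qquad
\fn=\prod_{y\in\cK}q_y^{\mu_y^2},\qquad
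\fe=\prod_{y\in\cK}q_y,\qquad
\fb=\prod_{y\ \mathrm{base}}q_y .
\]
We write $\fii(\cK)$, and so on, when the cluster must be named. Comparing exponents point by point gives
\begin{equation}\label{ineq}
\fii\,\fe\leq\fn^{1/2},\qquad \fe\,\fb\leq\fii,\qquad \fn\leq\fii^4 .
\end{equation}

For $f\in\cF(H)$, let $\cK(f)$ consist of the closed points of multiplicity at least $3$ that do not lie over a prime dividing $Q_0$, together with all singular points infinitely near to them. By \eqref{blow}, $\fii(\cK(f))$ is the product of $q_y^{\delta_y}$ over the base points. It divides $\ind(f)$, so it is $O(H^M)$.

Put $J^*(f)=\max(1,J(f))$. At most $n$ closed points of the curve lie over each prime, and those over divisors of $Q_0$ contribute $O(1)$ by (iii). So Lemma \ref{Jlocal} gives, with the invariants of $\cK(f)$,
\[
J^*(f)\ll\tau(\ind(f))^{C}\min\big(\fii^{1/2}\fb^{-1},\,\fii^{1/2-\theta}\big).
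\]
Multiplying the two bounds, we get
\begin{equation}\label{Jsq}
J^*(f)^2\ll\tau(\ind(f))^{2C}\beta(\cK(f)),\qquad\text{where }\beta=\fii^{1-\theta}\fb^{-1}.
\end{equation}
Moreover $|D_{K_f}|\ll H^{2M}\fii^{-2}$. The convexity bound $\zeta_K(1/2)\ll|D_K|^{1/4+\epsilon}$ therefore gives
\begin{equation}\label{convex}
\zeta_f(1/2)\ll H^{M/2+\epsilon}\,\fb(\cK(f))^{-1}.
\end{equation}

\begin{lemma}\label{trees}
If $p_0$ is large enough, the sum of $(\fe\fb)^{-1-\theta/2}$ over all clusters converges. In particular, there are $O(Y^2)$ clusters with $\fii\leq Y$.
\end{lemma}

\begin{proof}
For a point $y$, let $S_y$ be the sum of $\prod_{z\neq y}q_z^{-1-\theta/2}$ over the trees of depth at most $h$ rooted at $y$, with weights at the points $z\neq y$. We show by induction on $h$ that $S_y\leq2$. The exceptional curve of $y$ has at most $2q_y^d$ closed points of degree $d$. Each can receive at most $n$ weights. So
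\[
S_y\leq\prod_{d\geq1}\big(1+2nq_y^{-d(1+\theta/2)}\big)^{2q_y^d}\leq\exp\Big(4n\sum_{d\geq1}q_y^{-d\theta/2}\Big)\leq2,
\]
since $q_y>p_0$. The full sum is then at most $\prod_y(1+2nq_y^{-2-\theta})$, taken over closed points of $\mathcal X$. This converges, because at most $p^d$ closed points have $q_y=p^d$. The last assertion follows from \eqref{ineq}.
\end{proof}

\subsection{Global Theory}
The next lemma is a version for orders of the arithmetic Clifford theorem of Groenewegen \cite{Gro01}. For related bounds on successive minima see \cite{FHM19} and \cite{Vem22}; the latter also uses Kneser's theorem for fields.

\begin{lemma}\label{cliff}
Let $R$ be an order of discriminant $D_R$ in an $S_n$-field $K$, and let $\fa\subset R$ be an ideal of index $\fn$. The number of elements of $\fa$ all of whose conjugates have absolute value at most $T$ is
\[
\ll_n1+\Big(\frac{T^n}{\fn}\Big)^{1/2}+\frac{T^n}{\fn\,|D_R|^{1/2}} .
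\]
\end{lemma}

\begin{proof}
Let $\alpha_1\leq\cdots\leq\alpha_n$ and $1=\varrho_1\leq\cdots\leq\varrho_n$ be the successive minima of $\fa$ and of $R$ for the supremum norm. By Minkowski's second theorem,
\[
\prod\alpha_i\asymp\fn|D_R|^{1/2}\asymp\fn\prod\varrho_i .
\]
By \cite{HLX02}, two nonzero $\Q$-subspaces $U_1,U_2$ of $K$ satisfy $\dim U_1U_2\geq\dim U_1+\dim U_2-[F:\Q]$, where $U_1U_2$ is the span of the products and $F$ is the subfield stabilizing it. Here $F$ is $\Q$ or $K$. Hence $\dim U_1U_2\geq\min(n,\dim U_1+\dim U_2-1)$. Since $\fa R=\fa$, we obtain
\begin{equation}\label{minima}
\alpha_j/\alpha_i\leq\varrho_{j-i+1},\qquad 1\leq i\leq j\leq n.
\end{equation}

Suppose exactly $r$ of the $\alpha_i$ are at most $T$. The number to be estimated is $O(\Pi)$, where $\Pi=\prod_{i\leq r}T/\alpha_i$. The cases $r=0$ and $r=n$ give the first and third terms.

Let $0<r<n$. Move from the pair $(i,j)=(r,r+1)$ to $(1,n)$, at each step either lowering $i$ by one or raising $j$ by one. The $n-1$ pairs visited have differences $1,\dots,n-1$, and every index occurs in at least one of them. For each pair, $\alpha_j/\alpha_i=(\alpha_j/T)(T/\alpha_i)$, and both factors are at least $1$. So \eqref{minima} gives
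\[
\prod_{i\leq r}\frac T{\alpha_i}\prod_{j>r}\frac{\alpha_j}T\leq\prod_i\varrho_i .
\]
Multiplying by $T^n/\prod\alpha_i$ yields $\Pi^2\ll T^n/\fn$.
\end{proof}

\begin{prop}\label{count}
Uniformly in $H\geq1$ and in the cluster $\cK$,
\[
\#\{f\in\cF(H):\ f\text{ has type }\cK\}\ll1+H^N\fn^{-1/2}.
\]
Having type $\cK$ is a congruence condition. Its modulus is at most $\fii^3$ and involves only primes below $\cK$, and its density is $O(\fn^{-1/2})$.
\end{prop}

\begin{proof}
Blow up the points of $\cK$ in order, and let $E_y$ be the total transform of the exceptional curve of $y$. The pullback of any polynomial of type $\cK$ is a section of $\mathcal O(-\sum\mu_yE_y)$.

Fix $f_0\in\cF(H)$ of type $\cK$, with a root $\alpha$. Its strict transform is the spectrum of an order $R\supset\Z[\alpha]$. By \eqref{blow}, $[R:\Z[\alpha]]=\fii$, so $|D_R|^{1/2}\asymp H^M/\fii$. The sheaf $\mathcal O(-E_y)$ restricts to an invertible ideal of $R$. The index of an invertible ideal is multiplicative and is unchanged on passing to a larger order, so this ideal has index $q_y^{\mu_y}$. Hence $\mathcal O(-\sum\mu_yE_y)$ restricts to an ideal $\fa$ of index $\fn$.

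Every $f\in\cF(H)$ of type $\cK$ satisfies $f(\alpha)\in\fa$, and the conjugates of $f(\alpha)$ are $O(H^n)$. The element $f(\alpha)$ determines $f$. By Lemma \ref{cliff}, the number of such $f$ is
\[
\ll1+H^{n^2/2}\fn^{-1/2}+H^N\fii\,\fn^{-1}\ll1+H^N\fn^{-1/2}.
\]

Now let $q=\prod_yp_y^{\mu_y+1}\leq\fii^3$, where $p_y$ is the prime below $y$. The divisor of $q$ is at least $\sum(\mu_y+1)E_y$. So adding a multiple of $q$ to a polynomial of type $\cK$ does not change its order along any exceptional prime divisor. These orders determine the multiplicities, and hence the type is preserved. Finally $(q,Q_0)=1$, so the bound for the density follows from the first assertion by letting $H\to\infty$.
\end{proof}

\subsection{The Mean Square of $J(f)$}
Put
\[
\cF^\flat(H)=\{f\in\cF(H):\ \fn(\cK(f))>H^{2N}\},\qquad \cF^\sharp(H)=\cF(H)\setminus\cF^\flat(H).
\]
Let $\kappa=1/20$ and $\eta=\kappa\theta/4$. We call a positive locally constant function on $\cP(\widehat\Z)=\prod_p\cP(\Z_p)$ \emph{slowly varying} if it changes by a factor of at most $2$ when the component at a single prime is changed.

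\begin{thmx}\label{D}
The following estimates hold for $H\geq2$.
\begin{enumerate}
\item[(a)] $\sum_{f\in\cF^\flat(H)}|\zeta_f(1/2)|\ll H^{N-1}$.
\item[(b)] If $0\leq V\leq V^*$, where $\|V\|\leq H^\eta$ and $V^*$ is slowly varying, then
\[
\sum_{f\in\cF^\sharp(H)}J^*(f)^2V(f)\ll H^N\big(1+\E[V^*]\big).
\]
\end{enumerate}
\end{thmx}

\begin{proof}
For (a), we replace $\cK(f)$ by a smaller cluster.

\begin{claim}\label{sub}
For every $f\in\cF^\flat(H)$ there is a cluster $\cK'\subset\cK(f)$, with the same weights, such that $\fn(\cK')>H^{2N}$ and $\fe(\cK')\ll H^{N/2}$.
\end{claim}

By Proposition \ref{count}, each such $\cK'$ arises from $O(1)$ polynomials. It satisfies $\fb(\cK')\leq\fb(\cK(f))$ and $\fe(\cK')\fb(\cK')\ll H^M$. So \eqref{convex} and Lemma \ref{trees} bound the sum in (a) by
\[
H^{M/2+\epsilon}\sum_{\cK'}\frac1{\fb}\ll H^{M/2+N/2+M\theta/2+\epsilon}\sum_{\cK'}\frac1{(\fe\fb)^{1+\theta/2}}\ll H^{N-n/2+1/4+\epsilon}.
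\]
Since $n\geq3$, this proves (a).

For (b), note that \eqref{ineq} gives
\begin{equation}\label{key}
\beta\,\fn^{-1/2}\leq\fii^{-\theta}(\fe\fb)^{-1}\leq\fii^{-\theta/2}(\fe\fb)^{-1-\theta/2}.
\end{equation}
If $\fn\leq H^{2N}$, the count in Proposition \ref{count} is $O(H^N\fn^{-1/2})$. By \eqref{Jsq}, \eqref{key} and Lemma \ref{trees}, the $f\in\cF^\sharp(H)$ with $\fii(\cK(f))>H^\kappa$ therefore contribute
\[
\ll H^{N+\eta+\epsilon}\sum_{\fii>H^\kappa}\beta\,\fn^{-1/2}\ll H^{N+\eta+\epsilon-\kappa\theta/2}\ll H^N .
\]

For the remaining $f$ we treat the divisor function by the device of van der Corput and Landreau \cite{Lan89}. The part of $\ind(f)$ prime to $Q_0$ is $O(H^M)$. It has $O(1)$ prime factors above $H^{\kappa/2}$, and its other prime factors can be grouped into $O(1)$ products, each at most $H^\kappa$. Hence it has a divisor $d\leq H^\kappa$ with $\tau(\ind(f))^{2C}\ll\tau(d)^{C'}$.

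Let $\mathbf 1_{d,\cK}$ be the indicator of the condition that $d^2\mid\Disc f$ and $f$ has type $\cK$. By \eqref{Jsq}, the remaining $f$ contribute
\[
\ll\sum_{\substack{d\leq H^\kappa\\(d,Q_0)=1}}\ \sum_{\fii(\cK)\leq H^\kappa}\tau(d)^{C'}\beta(\cK)\sum_{\hgt(f)\leq H}\mathbf 1_{d,\cK}(f)V(f).
\]
The function $\mathbf 1_{d,\cK}$ has modulus at most $H^{5\kappa}$. Splitting into residue classes shows that the inner sum is
\[
2^nH^N\E[\mathbf 1_{d,\cK}V]+O(H^{N-1+5\kappa+\eta}).
\]
There are $O(H^{3\kappa})$ pairs $(d,\cK)$, and $\beta\leq H^\kappa$. So the error terms add up to $O(H^{N-1/2})$.

Let $\omega$ be the number of primes dividing $d\,\fii$. Since $V^*$ is slowly varying,
\[
\E[\mathbf 1_{d,\cK}V]\leq2^{\omega}\,\E[\mathbf 1_{d,\cK}]\,\E[V^*].
\]
It remains to show that $\sum_{d,\cK}2^\omega\tau(d)^{C'}\beta(\cK)\E[\mathbf 1_{d,\cK}]$ converges, the sum being over all $\cK$ and all $d$ prime to $Q_0$. This sum is an Euler product. For $p\nmid Q_0$ and $j\geq1$,
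\[
\PP(p^{2j}\mid\Disc f)\ll\min(p^{-2},p^{-2j/n}).
\]
The first bound follows from Hensel's lemma, because the hypersurface $\Disc=0$ has $O(p^{n-1})$ points modulo $p$, of which $O(p^{n-2})$ are singular. The second holds because $\Disc$ is a polynomial of degree $n-1$ in $a_n$ with leading coefficient $\pm n^n$.

Thus the terms with $d=p^j>1$ and $\cK$ empty add up to $O(p^{-2})$. For a nonempty cluster $\cK$ over $p$, the density bound in Proposition \ref{count} gives
\[
\beta\sum_{j\geq0}(j+1)^{C'}\E[\mathbf 1_{p^j,\cK}]\ll\beta\,\fn^{-1/2}(\log\fn)^{C'+1}\ll(\fe\fb)^{-1-\theta/2},
\]
by \eqref{key} and $\fn\leq\fii^4$. Lemma \ref{trees} shows that the Euler product converges.
\end{proof}

\begin{proof}[Proof of Claim \ref{sub}]
List the base points of $\cK(f)$ in order of decreasing $q_y$. Follow each by the points infinitely near to it, with predecessors first. Let $\cK'$ be the shortest initial segment with $\fn(\cK')>H^{2N}$. Let $y$ be its last point, and put $\cK''=\cK'\setminus\{y\}$.

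If $\cK''$ is empty, then $\fe(\cK')=q_y\leq\fii(\cK')^{1/3}\ll H^{M/3}$, which is enough. Otherwise $\cK''$ contains a base point $z$ with
\[
q_y\leq q_z^{\mu_z^2/4-1}.
\]
If $y$ is a base point, any earlier base point will do, since $\mu_z\geq3$. If not, let $z$ be the base point below $y$. The residue field of $y$ has degree at most $\lfloor\mu_z/2\rfloor$ over that of $z$, and $\lfloor\mu_z/2\rfloor\leq\mu_z^2/4-1$.

All weights are at least $2$. Therefore
\[
\fe(\cK')=q_yq_z\prod_{z'\in\cK''\setminus\{z\}}q_{z'}\leq\fn(\cK'')^{1/4}\leq H^{N/2}.\qedhere
\]
\end{proof}

\section{Proof of the Main Theorems}\label{sec5}

\subsection{Exponential Weights}
Let $\lambda_p(f)$ be the number of distinct roots of $f$ in $\mathbb F_p$, minus one. This function is invariant under scaling, and it takes values in $[-1,n-1]$. The values of $f$ at two distinct points of $\mathbb F_p$ are independent and uniform. So $\E[\lambda_p]=0$ and $\E[\lambda_p^2]=1-1/p$.

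\begin{lemma}\label{tilt}
Let $p>p_0$ and $|s-1/2|\leq1/\log p$. Let $r$ be real and sufficiently small in terms of $n$. Put $D_p=\zeta_{f,p}(s)/A_p(s)$. Then, with implied constants depending only on $n$,
\begin{align*}
\E[e^{r\lambda_p}]&=\exp\big(r^2/2+O(|r|^3+|r|/p)\big),\\
\E_s[e^{r\lambda_p}]&=\exp\big(r^2/2+rp^{-s}+O(|r|^3+|r|/p)\big),\\
\E\big[|D_p|e^{r\lambda_p}\big]&\leq\exp\big(O(r^2+1/p)\big).
\end{align*}
\end{lemma}

\begin{proof}
The first formula follows from Taylor's theorem. The coefficient of $p^{-s}$ in $\zeta_{f,p}(s)$ is $\lambda_p+1$. So Lemma \ref{ideals}(b) gives
\[
D_p=1+\lambda_pp^{-s}+\epsilon_p,\qquad \E|\epsilon_p|\ll1/p,\qquad \E[D_p]=1 .
\]
For the second formula, expand $\E_s[e^{r\lambda_p}]=1+\E[D_p(e^{r\lambda_p}-1)]$ and use $r^2p^{-1/2}\leq|r|^3+|r|/p$. For the third, use $|1+z|\leq1+\Re(z)+|z|^2/2$ with $z=\lambda_pp^{-s}$.
\end{proof}

For an even integer $t\geq0$, put $\exp_t(u)=\sum_{i\leq t}u^i/i!$. This polynomial is positive on $\R$, and
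\begin{equation}\label{trunc}
|\exp_t(u)-e^u|\leq e^{-t}\sum_{i>t}\frac{(e|u|)^i}{i!}\leq e^{3|u|-t}.
\end{equation}

\begin{prop}\label{lower}
Let $W\geq0$ depend only on the components at primes not dividing $\ell Q_0$. Suppose that
\[
\|W\|\leq H^\eta,\qquad \E_{1/2}[W]\geq1,\qquad \Big|\frac d{ds}\log\E_s[W]\Big|_{s=1/2}\leq\log H.
\]
If $H$ is sufficiently large, then, uniformly in $W$,
\[
\sum_{\substack{f\in\cF^\sharp(H)\\ L_f>0}}L_fJ(f)W(f)\gg H^N(\log H)\,\E_{1/2}[W].
\]
\end{prop}

\begin{proof}
Decompose $W$ as in the definition of $\|W\|$, multiply each term by $\mathbf 1_\Omega$, and apply Theorem \ref{C}. The total error is $O(H^{N-1/4+\eta})$. Since $\E_s[\mathbf 1_\Omega W]=\E_s[\mathbf 1_\Omega]\E_s[W]$, the main term is
\[
2H^Nm(1/2)\,\E_{1/2}[\mathbf 1_\Omega]\,\E_{1/2}[W]\Big(M\log H+\frac d{ds}\log\E_s[W]\Big|_{s=1/2}+O(1)\Big).
\]
Here $\E_{1/2}[\mathbf 1_\Omega]>0$, and the last factor is at least $\log H$ because $M\geq3$. By Theorem \ref{D}(a), the terms with $f\in\cF^\flat(H)$ contribute $O(H^{N-1+\eta})$.

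Now divide by $\zeta(1/2)$, which has the same sign as $m(1/2)$, and use \eqref{factor}. Dropping the terms with $L_f\leq0$ can only increase the sum. Finally, $0\leq Z(f_H,1/2;\phi)\ll1$.
\end{proof}

\subsection{Moments and Large Values}

\begin{proof}[Proof of Theorem \ref{A}]
Put $k'=k/(k-1)\leq2$. We choose three constants in turn: a large $p_2>\ell Q_0$, a large integer $j_0$, and a small $\alpha>0$. Let $x=H^\alpha$ and $x_j=x^{e^{-j}}$. Let $j$ run over the positive integers with $x_j\geq p_2$, and define
\[
P_j=\sum_{x_j<p\leq x_{j-1}}\frac{\lambda_p}{\sqrt p},\qquad t_j=2j_0j,\qquad W_j=\exp_{t_j}\big((k-1)P_j\big),\qquad W=\prod_jW_j .
\]
The sum of $1/p$ over each range is at most $2$. Over all the ranges together it is $\log\log x+O(1)$.

Let $|s-1/2|\leq1/\log x$. By Lemma \ref{tilt} and \eqref{trunc},
\[
\E_s[W_j]=\big(1+O(e^{-t_j})\big)\exp\sum_{x_j<p\leq x_{j-1}}\Big(\frac{(k-1)^2}{2p}+\frac{k-1}{p^{1/2+s}}+O(p^{-3/2})\Big).
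\]
If $j_0$ is large, it follows that throughout this disc
\begin{equation}\label{EW}
|\E_s[W]|\asymp(\log x)^{(k^2-1)/2}.
\end{equation}
By Cauchy's estimate, the logarithmic derivative of $\E_s[W]$ at $1/2$ is $O(\log x)$. It is at most $\log H$ in absolute value when $\alpha$ is small.

Next put
\[
V_j=(1+e^{-t_j/2})\exp_{t_j}(kP_j)+\Big(\frac{12kP_j}{t_j}\Big)^{2t_j},\qquad V=\prod_jV_j .
\]
We check that $W_j^{k'}\leq V_j$. If $k|P_j|\leq t_j/10$, then by \eqref{trunc} both truncated exponentials equal the full ones up to a relative error of at most $e^{-3t_j/5}$. So the first term of $V_j$ suffices. Otherwise
\[
W_j\leq\Big(\frac{10k|P_j|}{t_j}\Big)^{t_j}e^{t_j/10}\leq\Big(\frac{12k|P_j|}{t_j}\Big)^{t_j},
\]
and the second term suffices because $k'\leq2$.

By \eqref{trunc} and the inequality $(u/t)^t\leq e^{u-t}$ for $u\geq0$,
\[
V\leq V^*:=\prod_j\big(e^{kP_j}+4e^{24k|P_j|-t_j/2}\big).
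\]
Changing the component at $p$ multiplies $V^*$ by at most $e^{24kn/\sqrt p}$. So $V^*$ is slowly varying when $p_2$ is large. Lemma \ref{tilt} gives $\E[V^*]\ll(\log x)^{k^2/2}$.

Since $\|P_j\|\leq nx_{j-1}^{C_1+1}$, both $\|W\|$ and $\|V\|$ are at most $\prod_jx_{j-1}^{O(t_j)}=x^{O(j_0)}$. This is at most $H^\eta$ when $\alpha$ is small.

Let $\mathfrak S$ be the sum in Theorem \ref{A}. We have $(JW)^{k'}\leq J^{*2}V$. Proposition \ref{lower}, \eqref{EW}, H\"older's inequality and Theorem \ref{D}(b) now give
\begin{align*}
H^N(\log H)^{(k^2+1)/2}&\ll\mathfrak S^{1/k}\Big(\sum_{f\in\cF^\sharp(H)}J^*(f)^2V(f)\Big)^{1-1/k}\\
&\ll\mathfrak S^{1/k}\big(H^N(\log H)^{k^2/2}\big)^{1-1/k}.
\end{align*}
The theorem follows, since $k(k^2+1)/2-(k-1)k^2/2=k(k+1)/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Choose $H\asymp X^{1/(2M)}$ so that $|\Disc f|\leq X$ whenever $\hgt(f)\leq H$. Let $b$ be large in terms of $n$, and then let $\alpha>0$ be small in terms of $n$ and $\epsilon$. Put
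\[
\Lambda=\alpha\sqrt{\frac{\log H}{\log\log H}},\qquad P=\Lambda\sum_{\Lambda^4<p\leq\Lambda^8}\frac{\lambda_p}{\sqrt p},\qquad t=2\lceil b\Lambda^2\rceil,\qquad W=\exp_t(P).
\]
Then $\|W\|\leq\Lambda^{O_n(t)}\leq H^{\min(\eta,\epsilon)}$.

In what follows $p$ runs over $(\Lambda^4,\Lambda^8]$. We have $\sum1/p=\log2+o(1)$ and $\Lambda^3\sum p^{-3/2}=o(\Lambda)$. Put $\sigma=\frac12\Lambda^2\sum1/p$. For $|s-1/2|\leq1/(8\log\Lambda)$, Lemma \ref{tilt} gives
\[
\E_s[e^P]=\exp\Big(\sigma+\Lambda\sum p^{-1/2-s}+o(\Lambda)\Big).
\]
By the same lemma and \eqref{trunc}, $\E_s[W]-\E_s[e^P]\ll\exp(O_n(\Lambda^2)-t)\ll1$. Since $\sigma\asymp\Lambda^2$, the function $\log\E_s[W]-\sigma$ is holomorphic and $O(\Lambda)$ in this disc. Its derivative at $1/2$ is therefore $O(\Lambda\log\Lambda)=o(\log H)$. Proposition \ref{lower} gives
\begin{equation}\label{res}
\sum_{\substack{f\in\cF^\sharp(H)\\ L_f>0}}L_fJ(f)W(f)\geq H^N\exp\big(\sigma+(\log2+o(1))\Lambda\big).
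\end{equation}

By \eqref{trunc}, $W\leq V^*:=e^P+e^{3|P|-t}$. This function is slowly varying, and $\E[V^*]=\exp(\sigma+o(\Lambda))$. By Theorem \ref{D}(b), the terms with $L_f\leq e^{\Lambda/2}$ contribute at most
\[
H^N\exp\big(\sigma+(1/2+o(1))\Lambda\big)
\]
to \eqref{res}. Since $\log2>1/2$, the terms with $L_f>e^{\Lambda/2}$ contribute at least $H^N$. Each is $O(H^{M/2+2\epsilon})$, by \eqref{factor} and \eqref{convex}. So there are $\gg H^{N-M/2-2\epsilon}$ of them.

Distinct integers of a number field are at distance at least $1$ in the supremum norm. A field of degree $n$ thus contains $O(H^n)$ integers whose conjugates are all $O(H)$, and so it arises from $O(H^n)$ polynomials in $\cF(H)$. As $N-n=M$, we obtain
\[
\gg H^{M/2-2\epsilon}\gg X^{1/4-\epsilon/M}
\]
non-isomorphic fields with $L(1/2,\rho_K)>e^{\Lambda/2}$. Finally, $\Lambda\gg_{n,\epsilon}\sqrt{\log X/\log\log X}$.
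\end{proof}

\end{document}
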